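\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathptmx}

\theoremstyle{plain}
\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Corollary}[Theorem]{\sc Corollary}
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Remarks}[Theorem]{Remarks}

\newcommand{\F}{{\mathcal F}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\be}{{\bar\eta}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On non-linear variants of the $p$-curvature conjecture}
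\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the equal characteristic $0$ analog of the non-linear $p$-curvature
conjecture for all foliations of codimension one. For foliations on surfaces
we also prove a prime-to-$p$ form of the conjecture, both in equal
characteristic $p>0$ and in mixed characteristic. No bound on the degree or
on the genus of the leaves is assumed.
\end{abstract}

\section*{Introduction}

Let $\F$ be a foliation on a smooth complex variety, spread out over an
integral scheme $S$ of finite type over $\ZZ$. T. Ekedahl,
N. Shepherd-Barron and R. Taylor \cite{EST} conjectured that the leaves of
$\F$ are algebraic as soon as $\F_s$ is closed under $p$-th powers for all
closed points $s$ of a dense open subset of $S$. For the horizontal foliation
of a linear connection this is the Grothendieck--Katz conjecture. The latter is
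known for Gau{\ss}--Manin connections \cite{Ka}, in the solvable case
\cite{CC,An,Bo}, and for privileged local systems \cite{EG}. On the
non-linear side, J.-B. Bost \cite{Bo} treated leaves with the Liouville
property. Recent work concerns isomonodromy foliations \cite{LL}, equations
with separated variables \cite{Gr}, and the holonomy and integrability of
$p$-closed foliations \cite{Li1,Li2}.

\medskip

Three weaker forms of the linear conjecture are theorems. In each of them one
assumes that the closed fibres have finite monodromy, of order prime to the
residue characteristic. Y. Andr\'e \cite{An} and E. Hrushovski \cite{Hr}
settled equal characteristic $0$. For projective varieties, H. Esnault and
A. Langer \cite{EL} settled equal characteristic $p$, and H. Esnault and
M. Kisin \cite{EK} settled mixed characteristic. The main tool is Jordan's
theorem on finite linear groups. A foliation has no such group attached to
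it. Its algebraic leaves are branched over points which move with the leaf,
and their genus is unbounded even in a family with constant singularities
\cite{LN}. We prove the three statements for non-linear equations of the first
order.

\medskip

We begin with {\bf question 1}: consider an equation $y'=R(x,y,s)$, where $R$
is a rational function with algebraic coefficients and $s=(s_1,\dots,s_d)$ is
a parameter. Suppose that the general solution is algebraic for every
algebraic value of $s$ outside a hypersurface. Is it algebraic for generic
$s$?

\medskip

The answer is yes, and it remains so for foliations of codimension one in any
dimension (Theorem~\ref{char0} and Corollary~\ref{codim1}). The difficulty is
that there are only countably many algebraic parameters. So results which hold
outside a countable union of subvarieties, such as the specialization theorem
of G. Casale and D. Davy \cite{CD}, do not apply.

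\medskip

In positive characteristic we replace ``finite monodromy of order prime to
$p$'' by ``defined by a \emph{tame fibration}''. This is a morphism to a curve
whose general fibre is smooth and connected, and whose fibre components all
have multiplicity prime to $p$. This leads to {\bf question 2}: take a family
of foliated surfaces over an algebraically closed field $k$ of characteristic
$p$, all of whose closed fibres are defined by tame fibrations. Is the
geometric generic fibre defined by a fibration?

\medskip

The dichotomy is the one found in \cite[Theorem~5.1]{EL}. The answer is yes if
$k\neq\bar\FF_p$ (Theorem~\ref{main} 2)) and no if $k=\bar\FF_p$
(Remarks~\ref{examples}). Over any $k$, a dense set of such fibres already
forces the generic foliation to be a fibration, or to be of a very special
kind which we call Euclidean (Theorem~\ref{main} 1)).

\medskip

Finally we come to {\bf question 3}: take a foliation on a complex surface,
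almost all of whose reductions are defined by tame fibrations. Are its leaves
algebraic?

\medskip

Again the answer is yes, and less is needed. The conjecture of \cite{EST} holds
for every foliation on a surface which has a \emph{dense} set of such
reductions (Theorem~\ref{mixed}). We do not prove that conjecture in general,
nor the Grothendieck--Katz conjecture. Tameness is essential to our argument
(see Remark~\ref{wild}).

\medskip

Our substitute for Jordan's theorem is Proposition~\ref{jordan}. It rests on
an inequality (Theorem~\ref{variance}) which says that in a fibration of large
degree the multiplicity is nearly constant on each fibre. One can then count
as F. Klein did for the finite subgroups of ${\rm PGL}_2$. The inequality
adapts D. Mumford's use of the Hodge index theorem \cite{Mu}, with vertical
corrections in the spirit of S. Zhang \cite{Zh}. In characteristic $0$, limits
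of integrable foliations with leaves of bounded genus were studied by
J. V. Pereira and R. Svaldi \cite{PS}, and the recent preprint \cite{PP} is
devoted to Poincar\'e's problem. We have not compared our method with that of
\cite{PP}, and we claim no priority for degree bounds in characteristic $0$.
The passage from Euclidean foliations to fibrations follows the plan of
\cite{EL}. It uses the specialization arguments of N\'eron and Serre in equal
characteristic, and Bost's theorem on algebraic subgroups in mixed
characteristic.

\section{Preliminaries on foliations and tame fibrations}

Let $X$ be a smooth connected projective surface over an algebraically closed
field $k$. A \emph{foliation} $\F$ on $X$ is given by a line bundle $N$ and a
section $\omega\in H^0(X,\Omega^1_X\otimes N)$ with finitely many zeros. Thus
$N^{-1}$ is a saturated subsheaf of $\Omega^1_X$. The kernel
$T_\F\subset T_X$ of $\omega$ is a line bundle, with dual $K_\F=K_X\otimes N$.
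A non-zero rational $1$-form \emph{defines} $\F$ if it is proportional to
$\omega$. In characteristic $0$, a \emph{rational first integral} is a
rational function whose differential defines $\F$. Its existence is equivalent
to the algebraicity of the leaves. In characteristic $p$, we say that $\F$ is
\emph{$p$-closed} if $T_\F$ is stable under $D\mapsto D^p$.

\begin{Definition}
A \emph{fibration} is a morphism $f:X\to B$ onto a smooth projective curve,
with $f_*\sO_X=\sO_B$ and with smooth generic fibre. It \emph{defines} the
foliation for which $N^{-1}$ is the saturation of $f^*\Omega^1_B$. It is
\emph{tame} if the multiplicity of every component of every fibre is
invertible in $k$.
\end{Definition}

We write $F_b$ for the fibre over $b\in B$, $R_b$ for its reduction, and $F$
for the numerical class of a fibre. Let $f$ be tame. Near a smooth point of
$R_b$ which lies on a component of multiplicity $m$, there are formal
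coordinates $(x,w)$ in which $f=w^m$. So $\omega$ does not vanish there, and
\begin{equation}\label{conormal}
N^{-1}\simeq f^*K_B\otimes\sO_X\Big(\sum_b(F_b-R_b)\Big).
\end{equation}
In particular, $N\cdot F=0$. We will construct fibrations by means of the
following lemma.

\begin{Lemma}\label{descent}
Let $\pi:Y\to X$ be a separable generically finite morphism of smooth
connected projective surfaces. Let $g:Y\to C$ be a separable morphism onto a
smooth projective curve, with $dg$ proportional to $\pi^*\omega$, and let
$\Phi$ be a fibre of $g$. If $(\pi_*\Phi)^2=N\cdot\pi_*\Phi=0$, then $\F$ is
defined by a fibration.
\end{Lemma}

\begin{proof}
Composing with a separable map, we may assume that $C=\PP^1$. For two general
fibres of $g$, the divisors $\pi_*\Phi_1$ and $\pi_*\Phi_2$ are non-zero and
linearly equivalent, and they have no common component. Hence they are
disjoint and define a morphism $X\to\PP^1$. Let $f:X\to B$ be its Stein
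factorization. As $k(B)$ is algebraically closed in $k(X)$, we have $df\ne0$.

Since $\pi^*F\cdot\Phi=0$, the map $f\pi$ factors through the Stein
factorization of $g$. So $\pi^*df$ is proportional to $dg$, and $df$ is a
non-zero map $f^*K_B\to N^{-1}$. Its divisor of zeros has degree $-N\cdot F=0$
on $F$, so it is contained in fibres. Outside of this divisor and of the zeros
of $\omega$, the morphism $f$ is smooth.
\end{proof}

\section{Multiplicities in the fibres of a tame fibration}

Let $f:X\to B$ be a tame fibration defining $\F$. We fix a very ample divisor
$H$ on $X$ and call $n=H\cdot F$ the \emph{degree} of $f$. For a fibre
$F_b=\sum_im_iC_i$ we set
\[
d_i=H\cdot C_i,\qquad r_b=\sum_id_i,\qquad \epsilon_b=\frac{r_b}n,\qquad
c_b=\sum_im_id_i\Big(\frac1{m_i}-\epsilon_b\Big)^2 .
\]
Since $\sum_im_id_i=n$, the number $\epsilon_b$ is the mean and $c_b/n$ is the
variance of the $1/m_i$ with respect to the weights $m_id_i$.

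\begin{Theorem}\label{variance}
The numbers $-N^2$ and $K_\F\cdot H+H^2/n$ are non-negative, and
\[
\sum_{b\in B}c_b\ \le\ (-N^2)\Big(K_\F\cdot H+\frac{H^2}n\Big).
\]
\end{Theorem}

\begin{proof}
Let $B_0\subset B$ be the finite set of points over which $f$ is not smooth.
By Bertini's theorem we may assume that $H$ is a smooth connected curve which
meets every $R_b$, $b\in B_0$, transversally at smooth points. Then $H$ avoids
the zeros of $\omega$.

Consider the $\QQ$-divisors $V_b=R_b-\epsilon_bF_b$. They satisfy
$V_b\cdot H=0$, so $V_b^2\le0$. By \eqref{conormal}, the class $N-\sum_bV_b$
is numerically proportional to $F$. Therefore
\begin{equation}\label{sigma}
\sigma:=-N^2=-\sum_bV_b^2\ge0 .
\end{equation}

The scheme $X\times_BH$ is flat over $H$ with geometrically integral generic
fibre, so it is integral. Let $Z$ be its normalization, with projections
$p_1:Z\to X$ and $p_2:Z\to H$. The map $p_1$ is finite of degree $n$. The
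diagonal of $H$ lifts to a section $\Gamma\subset Z$ of $p_2$.

We claim that $p_2$ is smooth along $\Gamma$ and that $T_{Z/H}\to p_1^*T_X$
vanishes nowhere on $\Gamma$. This is clear over $B\setminus B_0$. Let
$P\in H$ lie over $b\in B_0$, on a component of multiplicity $m_P$. Choose
formal coordinates at $P$ with $f=w^{m_P}$ and $H=\{x=0\}$, and let $w'$ be
the restriction of $w$ to $H$. At $(P,P)$ the fibre product is given by
$w^{m_P}=w'^{\,m_P}$. As $m_P$ is invertible in $k$, this is a union of $m_P$
smooth branches, which are separated in $Z$. The section $\Gamma$ lies on the
branch $w=w'$, where the claim is evident. It follows that the normal bundle
of $\Gamma$ is $T_\F|_H$, so $\Gamma^2=-K_\F\cdot H$.

The Cartier divisor $D=n\Gamma-p_1^*H$ has degree $0$ on the fibres of $p_2$.
From $\Gamma\cdot p_1^*H=H^2$ and $(p_1^*H)^2=nH^2$ we get
\begin{equation}\label{Dsquare}
D^2=-n^2\Big(K_\F\cdot H+\frac{H^2}n\Big).
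\end{equation}
By the Hodge index theorem on a resolution of $Z$, every $\QQ$-Cartier divisor
of degree $0$ on the fibres of $p_2$ has non-positive square. This proves the
first assertion. If $\sigma=0$, then Zariski's lemma shows that all $V_b$
vanish, and so do all $c_b$. So let $\sigma>0$.

For $P\in H$ over $b\in B_0$, let $W_P$ be the part of $p_1^*V_b$ which lies
in $p_2^{-1}(P)$. The $W_P$ are $\QQ$-Cartier and pairwise disjoint. Over the
completion of $B$ at $b$, the surface $Z$ splits into pieces indexed by the
points $P$, and the piece of $P$ has degree $m_P$ over $X$. Hence
$p_{1*}W_P=m_PV_b$. Let $v_P=1-\epsilon_bm_P$ be the coefficient of $V_b$ at
$P$. The projection formula gives
\[
W_P^2=m_PV_b^2\ge-m_P\sigma,\qquad W_P\cdot p_1^*H=0,\qquad
W_P\cdot\Gamma=v_P .
\]
With $a_P=nv_P/(m_P\sigma)$ we obtain
\[
0\ge\Big(D+\sum_Pa_PW_P\Big)^2\ge D^2+\sum_P\big(2na_Pv_P-a_P^2m_P\sigma\big)
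=D^2+\frac{n^2}\sigma\sum_P\frac{v_P^2}{m_P}.
\]
Exactly $d_i$ of the points $P$ lie on $C_i$, so
$\sum_Pv_P^2/m_P=\sum_bc_b$. We conclude by \eqref{Dsquare}.
\end{proof}

\section{Fibrations of large degree: a substitute for Jordan's theorem}
\label{s:jordan}

We keep the notation of the previous section and denote by $g_B$ the genus of
$B$. A \emph{Euclidean signature} on $B$ is a function
$b\mapsto e_b\in\{1,2,\dots,\infty\}$, equal to $1$ almost everywhere, whose
finite values are invertible in $k$ and which satisfies
\begin{equation}\label{euclid}
\sum_b\Big(1-\frac1{e_b}\Big)=2-2g_B .
\end{equation}
Either $g_B=1$ and all $e_b$ are $1$, or $g_B=0$ and the values different from
$1$ are
\[
(2,2,2,2),\quad(3,3,3),\quad(2,4,4),\quad(2,3,6),\quad(2,2,\infty)
\quad\hbox{or}\quad(\infty,\infty).
\]
Let $e\in\{1,2,3,4,6\}$ be the least common multiple of the finite values.
There is a rational section $\xi$ of $K_B^{e}$ with divisor
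$-\sum_be(1-1/e_b)\,b$. By \eqref{conormal}, the divisor of $f^*\xi$ as a
rational section of $N^{-e}$ is
\begin{equation}\label{Delta}
\Delta=\sum_b\ \sum_{C_i\subset F_b}e\Big(\frac{m_i}{e_b}-1\Big)C_i .
\end{equation}
Write $\Delta=\Delta_+-\Delta_-$ with $\Delta_\pm$ effective and without
common components. We call $H\cdot(\Delta_++\Delta_-)$ the \emph{defect} of
the signature.

\begin{Proposition}\label{jordan}
There is an integer $n_0$, depending only on the numbers $N^2$, $N\cdot H$,
$K_\F\cdot H$ and $H^2$, and not on $k$, such that every tame fibration of
degree $n>n_0$ admits a Euclidean signature of defect at most $n_0$.
\end{Proposition}

\begin{proof}
Take a sequence of tame fibrations, over varying fields, for which the four
numbers are fixed and $n\to\infty$. It suffices to find signatures of bounded
defect along a subsequence. By Theorem~\ref{variance} we have $\sum_bc_b\le c$
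for a constant $c$. Intersecting \eqref{conormal} with $H$ gives
\begin{equation}\label{RH}
\sum_b(1-\epsilon_b)=2-2g_B-\frac{N\cdot H}n .
\end{equation}

Among the multiplicities of $F_b$, choose one, $e_b$, for which
$|1/e_b-\epsilon_b|$ is minimal. Then
\begin{equation}\label{close}
|1/e_b-\epsilon_b|\le\sqrt{c/n}.
\end{equation}
If $m_i\ne e_b$, then
$|1/m_i-\epsilon_b|\ge\frac12|1/m_i-1/e_b|\ge1/(4e_b^2)$. Hence
\begin{equation}\label{few}
\Big|r_b-\frac n{e_b}\Big|\ \le\ u_b:=\sum_{m_i\ne e_b}m_id_i\ \le\
16\,e_b^4\,c_b .
\end{equation}

All terms on the left of \eqref{RH} are non-negative. By \eqref{few}, those
with $e_b=1$ add up to at most $16c/n$. By \eqref{close}, each of the others
is at least $1/2-\sqrt{c/n}$. So for large $n$ we have $g_B\le1$, and at most
four points $b$ have $e_b\ge2$. Passing to a subsequence, we may assume that
$g_B$ and the number of these points are constant, and that each of their
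$e_b$ is constant or tends to infinity. In the latter case we redefine $e_b$
to be $\infty$. In the limit \eqref{RH} becomes \eqref{euclid}. The finite
$e_b$ are multiplicities, so they are invertible in $k$. Thus we have a
Euclidean signature, and in particular its finite values are at most $6$.

By \eqref{few}, the sum of the $u_b$ over the points with $e_b<\infty$ is at
most $16\cdot6^4c$. Comparing \eqref{euclid} with \eqref{RH} we get
\[
\sum_{e_b=\infty}r_b=N\cdot H-\sum_{e_b<\infty}\Big(r_b-\frac n{e_b}\Big)
\le N\cdot H+16\cdot6^4c .
\]
The defect is at most $6\sum_{e_b<\infty}u_b+6\sum_{e_b=\infty}r_b$, so it is
bounded.
\end{proof}

A Euclidean signature has the following geometric meaning. Extracting an
$e$-th root $\theta$ of $\xi$ gives a connected cyclic cover $\bar G\to B$ of
degree $e$. Its ramification index over $b$ is $e_b$ if $e_b<\infty$, and $1$
otherwise. The form $\theta$ has no zeros, and its only poles are simple poles
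over the points with $e_b=\infty$. So the complement $G$ of the poles is an
elliptic curve or $\GG_m$, and $\theta$ is an invariant form on $G$.

Let $\pi:Y\to X$ be any smooth projective model over $X$ of the field
$k(X)\otimes_{k(B)}k(\bar G)$. Since $\bar G$ is finite over $B$, the map
$f\pi$ lifts to a morphism $g:Y\to\bar G$, and
\begin{equation}\label{cover}
g_*\sO_Y=\sO_{\bar G},\qquad (g^*\theta)^{e}=\pi^*f^*\xi,\qquad
\pi_*(\hbox{fibre of }g)\equiv F .
\end{equation}
The form $g^*\theta$ is closed and logarithmic, and its poles lie over the
support of $\Delta$. Note that the pair $(e,\Delta)$ determines $f^*\xi$ up to
a scalar. So it determines the field $k(Y)$, and $g^*\theta$ up to a scalar,
without any reference to $f$.

\begin{Definition}\label{def:euclid}
A foliation $\F$ is \emph{Euclidean} if for some $e\in\{1,2,3,4,6\}$
invertible in $k$ there is a non-zero rational section $\tau$ of $N^{-e}$ with
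the following properties.
\begin{itemize}
\item[1)] The intersection form on the components of $\dv\tau$ is negative
semi-definite.
\item[2)] The cover extracting an $e$-th root $\alpha$ of $\tau$ has a smooth
connected projective model $\pi:Y\to X$ on which the preimage $E$ of the
support of $\dv\tau$ has simple normal crossings, and $\alpha$ is a closed
form in $H^0(Y,\Omega^1_Y(\log E))$.
\end{itemize}
\end{Definition}

\section{Families of tame fibrations}

Let $S$ be an integral scheme of finite type over $\ZZ$ or over an
algebraically closed field $k$, and let $\be$ be a geometric generic point. A
\emph{family of foliated surfaces} over $S$ is a smooth projective morphism
$X\to S$ with geometrically connected fibres of dimension $2$, together with a
line bundle $N$ and a section $\omega$ of $\Omega^1_{X/S}\otimes N$ which has
finitely many zeros on each fibre. We write $\F_s$ for the foliation on the
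geometric fibre over $s$. To \emph{refine} $S$ means to replace it by an
integral finite cover of a dense open subset. This affects neither the
assumptions nor the conclusions below.

\begin{Theorem}\label{main}
Let $\Sigma$ be the set of closed points $s\in S$ for which $\F_s$ is defined
by a tame fibration.
\begin{itemize}
\item[1)] If $\Sigma$ is dense, then $\F_\be$ is defined by a fibration or it
is Euclidean.
\item[2)] Assume that $S$ is a $k$-variety and that $k$ is not algebraic over
a finite field. If $\Sigma$ contains all closed points of a dense open subset,
then $\F_\be$ is defined by a fibration.
\end{itemize}
\end{Theorem}

\begin{proof}[Proof of 1)]
Fix a relatively very ample $H$, and a tame fibration $f_s$ defining $\F_s$
for each $s\in\Sigma$. The four numbers of Proposition~\ref{jordan} do not
depend on $s$. Let $n_0$ be the corresponding integer.

Suppose first that $f_s$ has degree at most $n_0$ for a dense set of $s$. By
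\eqref{RH} the genus of its base is bounded, so the base has a separable map
of bounded degree to $\PP^1$. We obtain morphisms $g:X_s\to\PP^1$ of bounded
degree such that
\[
dg\ne0,\qquad dg\wedge\omega=0,\qquad N\cdot g^*\sO(1)=0 .
\]
Morphisms of bounded degree are parametrized by an $S$-scheme of finite type,
on which these conditions are constructible. So such a morphism exists on
$X_\be$, and $\F_\be$ is defined by a fibration by Lemma~\ref{descent}.

After shrinking $S$ we may therefore assume that every $f_s$ has degree
$>n_0$. Proposition~\ref{jordan} yields a pair $(e_s,\Delta_s)$ for each
$s\in\Sigma$. The pairs of effective divisors of degree at most $n_0$ on the
fibres of $X\to S$ form an $S$-scheme $T$ of finite type. Let $t_s\in T$ be
the point given by $(\Delta_{s,+},\Delta_{s,-})$.

An effective divisor algebraically equivalent to $\Delta_{s,\pm}$ is contained
in fibres of $f_s$. Its degree is smaller than that of a fibre, so it is
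supported on the singular fibres. There are only finitely many such divisors.
Thus $t_s$ is isolated in its fibre over $S$. It follows that those components
of the closure of $\{t_s\}$ which dominate $S$ are generically finite over
$S$. After refining $S$, this closure is a finite union of sections. So there
are finitely many pairs $(e_j,\Delta_j)$, with $\Delta_j$ a relative divisor
on $X$, such that $\Sigma$ is the union of the sets
\[
\Sigma_j=\{s\in\Sigma:\ (e_s,\Delta_s)=(e_j,\Delta_j|_{X_s})\}.
\]
Shrinking $S$, we discard those $\Sigma_j$ which are not dense.

Fix $j$ and drop it from $e_j$ and $\Delta_j$. We may assume that $e$ is
invertible on $S$. The line bundles $\sO(\Delta)$ and $N^{-e}$ are isomorphic
on a dense set of fibres, hence on $X_\be$. Let $\tau$ be a rational section
of $N^{-e}$ with divisor $\Delta$. The cover extracting its $e$-th root
$\alpha$ is irreducible over the points of $\Sigma_j$, hence over $\be$. We
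resolve its singularities over $\be$ and refine $S$. This gives a smooth
projective family $Y\to S$, a morphism $\pi:Y\to X$, and a relative simple
normal crossings divisor $E$, the preimage of the support of $\Delta$, whose
components have geometrically irreducible fibres.

For $s\in\Sigma_j$, the surface $Y_s$ is a model of the cover described in
Section~\ref{s:jordan}. So there is a morphism $g_s:Y_s\to\bar G_s$ satisfying
\eqref{cover}, and after rescaling $\theta_s$ we have
\begin{equation}\label{alpha}
\alpha_s=g_s^*\theta_s .
\end{equation}
Thus $\alpha_s$ is closed and logarithmic along $E_s$ for a dense set of $s$,
and the same holds for $\alpha_\be$. The components of $\Delta_\be$ specialize
to divisors contained in fibres of $f_s$, so their intersection form is
negative semi-definite. Hence $\F_\be$ is Euclidean.
\end{proof}

For the second part we need a specialization lemma. The argument is due to
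Serre (see \cite[10.6]{Se} and \cite{No}). The assertion on sections is a case
of N\'eron's theorem, which plays the same role in \cite{EL}.

\begin{Lemma}\label{special}
Let $S$ be a smooth variety over an algebraically closed field $k$ which is
not algebraic over a finite field, and let $L\subset k$ be a finitely
generated subfield. Suppose given finitely many abelian schemes $A$ over $S$,
finitely many non-torsion sections $z$ of abelian schemes $P$ over $S$, and
finitely many non-constant functions $\varphi\in\sO(S)$. Then there is a point
$s\in S(k)$ such that all the maps
$\End(A_\be)\otimes\QQ\to\End(A_s)\otimes\QQ$ are bijective, no $z(s)$ is
torsion, and no $\varphi(s)$ lies in $L$.
\end{Lemma}

\begin{proof}
We may assume that $d=\dim S>0$. Descend the data to a variety $S_0$ over an
infinite finitely generated field $k_0$ with $L\subset k_0\subset k$. Such a
field is Hilbertian \cite[Chapter~9]{La}. After shrinking there is a finite
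\'etale map $u:S_0\to U\subset{\mathbb A}^d$. Raising the coordinates to a
large power invertible in $k$, we arrange that no $\varphi$ lies in $k_0(u)$.
Shrinking again, each $\varphi$ generates a subcover of $u$, \'etale of degree
$>1$ over $U$.

Let $\ell$ be a prime invertible in $k$. Each $z$ defines a Kummer extension
of $\ZZ_\ell$ by $T_\ell P$. Let $\Pi$ be the image of $\pi_1(S_0)$ acting on
the direct sum of these extensions and of the $T_\ell A$. It is a compact
$\ell$-adic Lie group, so its Frattini subgroup is open. This subgroup defines
a connected finite \'etale cover $S_1\to S_0$. Choose a point of $U(k_0)$
whose fibre in $S_1$ is connected, and let $s$ lie above it. Then the Galois
group of $k_0(s)$ maps onto $\Pi$, and $\varphi(s)\notin k_0$.

Every endomorphism of $A_s$ commutes with an open subgroup of $\Pi$. By Tate's
conjecture on endomorphisms of abelian varieties over finitely generated
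fields \cite{Fa,Za}, it lies in $\End(A_\be)\otimes\QQ_\ell$. This gives the
first assertion. The group $P(k_0(S_0))$ is finitely generated, so the Kummer
extension of $z$ does not split over $\QQ_\ell$ as a representation of $\Pi$.
Hence $z(s)$ is not torsion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} 2)]
We may assume that $\dim S>0$ and $\Sigma=S(k)$. By the proof of 1), we may
also assume that $S(k)$ is the union of finitely many sets $\Sigma_j$, each
with its triple $(Y,E,\alpha)$. We make the following preparations for every
$j$, refining $S$ when necessary.

\medskip

(a) Suppose that $s\in\Sigma_j$ and $G_s=\GG_m$. The divisors of zeros and of
poles of $g_s$ are connected fibres supported on $E_s$. By Zariski's lemma
each of them is determined by its support up to a rational factor, and they
have the same degree. So there is a finite set of numerically trivial divisors
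$D$ supported on $E$, with disjoint positive and negative parts, such that
$\dv g_s$ is always an integral multiple of some $D_s$.

If $D_\be$ has finite order $o$ in $\Pic(Y_\be)$, we write $oD=\dv g_D$ with a
morphism $g_D:Y\to\PP^1_S$. We arrange that $D_s$ has order $o$ for all $s$,
and that $dg_D\wedge\alpha$ vanishes on all fibres or on none.

We spread out $\Pic^0(Y_\be)_{\rm red}$ to an abelian subscheme $P$ of
$\Pic(Y/S)$. Its fibres are the $\Pic^0(Y_s)_{\rm red}$, as they have the
right dimension. If $D_\be$ has infinite order, a multiple of $D$ gives a
non-torsion section $z$ of $P$. A section of $Y\to S$ yields a morphism
$a:Y\to A=P^\vee$, which is the Albanese map on each fibre. Recall that $a^*$
is injective on invariant $1$-forms, also in characteristic $p$ \cite{Ig}.

\medskip

(b) Let $k$ have characteristic $0$. Let $G_1,G_2,\dots$ represent the isogeny
classes of elliptic quotients of $A_\be$, with non-zero invariant forms
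$\theta_i$. The action on $\theta_i$ embeds the field
$L_i=\End(G_i)\otimes\QQ$ into $k$. Choose an $L_i$-basis $(q_{i\nu})_\nu$ of
$\Hom(A_\be,G_i)\otimes\QQ$. The forms $\beta_{i\nu}=a^*q_{i\nu}^*\theta_i$ are
linearly independent. We complete them to a basis of the logarithmic
$1$-forms on $(Y,E)$, valid on every fibre. We rescale $\alpha$ so that its
coordinates in this basis are regular functions on $S$, one of which is $1$.

\medskip

(c) Let $k$ have characteristic $p$. Call a non-zero invariant form on an
elliptic curve over $\be$ \emph{normalized} in the following two cases: the
curve is ordinary and the form is fixed by the Cartier operator, or the curve
is supersingular and the form comes from a form over $\bar\FF_p$ chosen once
for each of the finitely many supersingular curves.

There are only finitely many non-zero forms $\beta=a^*q^*\theta$, where $q$ is
a homomorphism from $A_\be$ to an elliptic curve and $\theta$ is normalized.
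In the ordinary case this holds because the invariant forms on $A_\be$ fixed
by the Cartier operator form a finite group. In the supersingular case $\beta$
depends only on $q$ modulo $p$. We arrange that each $\beta$ is regular and
non-zero on all fibres, and that $\beta\wedge\alpha$ vanishes on all fibres or
on none.

\medskip

We now choose $s\in S(k)$ by Lemma~\ref{special}, applied to all the $A$, all
the sections $z$ of (a), all the non-constant coordinates of (b), and the
field $L$ generated by the $L_i$. This point lies in some $\Sigma_j$, which we
fix. It suffices to find a separable morphism $g$ from $Y_\be$ onto a curve
such that $dg\wedge\alpha=0$ and such that its fibre class specializes to a
multiple of that of $g_s$. Indeed, the numerical conditions of
Lemma~\ref{descent} can then be checked at $s$, where they follow from
\eqref{cover} and $F^2=N\cdot F=0$.

Assume that $G_s=\GG_m$. Then the divisor $D$ attached to $g_s$ in (a) is
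torsion at $s$, hence at $\be$. So $g_s$ is a scalar multiple of a power of
$g_D|_{Y_s}$. By \eqref{alpha} we have $dg_D\ne0$ and $dg_D\wedge\alpha=0$ on
$Y_s$, and therefore on $Y_\be$. We take $g=g_D$.

Assume that $G_s$ is an elliptic curve. For a suitable origin we have
$g_s=q_sa_s$ with a homomorphism $q_s:A_s\to G_s$. As $g_{s*}\sO=\sO$, the map
$q_s$ does not factor through an isogeny of degree $>1$ onto $G_s$. So its
kernel is an abelian variety. Compose $q_s$ with a non-zero homomorphism
$G_s\to A_s$. By the choice of $s$, a non-zero multiple of the result is the
specialization of some $u\in\End(A_\be)$. The image of $u$ has dimension $1$,
as one sees on Tate modules. Let
\[
q:A_\be\longrightarrow G=A_\be/(\ker u)^0_{\rm red}
\]
be the quotient map, which is smooth.

Take a discrete valuation ring $R$ dominating $\sO_{S,s}$, whose fraction
field is a sufficiently large finite extension of $k(S)$. The elliptic curve
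$G$ has good reduction $G_0$ over $R$, and $q$ specializes to a map
$q_0:A_s\to G_0$. The specialization of $u$ factors through $q_0$. So $q_0$ is
non-zero and kills $\ker q_s$, that is, $q_0=\iota q_s$ for an isogeny
$\iota$. Put $g=qa$. Its fibre class specializes as required. If $\theta\ne0$
is an invariant form on $G$ which is regular over $R$, then $\beta=g^*\theta$
is non-zero, and by \eqref{alpha} it specializes to a scalar multiple of
$\alpha_s$. It remains to see that $\beta\wedge\alpha=0$.

In characteristic $0$ we take for $\theta$ a generator over $R$. Since $\iota$
is separable, $\beta_s\ne0$. The form $\beta$ is proportional to a combination
$\sum_\nu x_\nu\beta_{i\nu}$ with $x_\nu\in L_i$. So all coordinates of
$\alpha_s$ lie in $L$. By the choice of $s$, all coordinates of $\alpha$ are
constant. Hence $\alpha$ is proportional to $\beta$.

In characteristic $p$ we take for $\theta$ a normalized form. It is regular
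over $R$. This is clear if $G$ is supersingular. If $G$ is ordinary and
$\theta=x\theta_R$ with a generator $\theta_R$, then $x^{p-1}$ is the Hasse
invariant of $(G,\theta_R)$, which lies in $R$. So $\beta$ is one of the forms
of (c). Since $\beta\wedge\alpha$ vanishes on $Y_s$, it vanishes on $Y_\be$.
\end{proof}

\begin{Remarks}\label{examples}
\begin{enumerate}
\item Density of $\Sigma$ is not enough in 2). Let $C$ be an elliptic curve
over $\bar\QQ$ with invariant form $\theta$. On $C\times C$, the foliation
given by $p_1^*\theta+s\,p_2^*\theta$ is defined by a fibration for
$s\in\QQ$, but not for generic $s$.

\item Part 2) is false over $k=\bar\FF_p$. We adapt \cite[Remarks~5.4]{EL}.
Let $C$ be a supersingular elliptic curve, and let $M$ be a line bundle of
degree $0$ on $C\times S\to S$ such that $M_\be$ has infinite order. Let
$X=\PP(\sO\oplus M^p)$, with its two sections $C_0$ and $C_\infty$. If $y$ is
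the fibre coordinate given by the $p$-th power of a local frame of $M$, then
$dy/y$ is a global form. It defines a foliation with $N=\sO(C_0+C_\infty)$.
For $s\in S(k)$, the bundle $M_s$ has finite order $m$ prime to $p$, and $y^m$
gives a tame fibration defining $\F_s$. A fibration defining $\F_\be$ would
satisfy $N\cdot F=0$. Then $C_0$ would support a fibre, and its normal bundle
$M_\be^{\pm p}$ would be torsion.
\end{enumerate}
\end{Remarks}

\section{Analog of the non-linear conjecture in equal characteristic $0$}

In characteristic $0$ every fibration is tame, and we can also allow first
integrals with points of indeterminacy.

\begin{Theorem}\label{char0}
Let $S$ be a variety over an algebraically closed field $k$ of characteristic
$0$, and let $(X,\F)$ be a family of foliated surfaces over $S$. If $\F_s$ has
a rational first integral for all closed points $s$ of a dense open subset of
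$S$, then so does $\F_\be$.
\end{Theorem}

\begin{proof}
A zero of $\omega$ is called \emph{reduced} if the linear part of a local
generator of $T_\F$ has eigenvalues $\mu\ne0$ and $\lambda\mu$, where
$\lambda\notin\QQ_{>0}$. At most two invariant branches pass through a reduced
zero. By Seidenberg's theorem, all zeros become reduced after finitely many
blow-ups (see \cite[Chapter~1]{Br} for both facts). We perform these blow-ups
on $X_\be$ and refine $S$. Then the zeros of $\omega$ are given by finitely
many sections. For each of them $\mu$ is a unit and $\lambda$ is a regular
function on $S$.

Suppose that $\lambda(s)\notin\QQ_{>0}$ for some $s\in S(k)$. A first integral
$h$ of $\F_s$ is not indeterminate at the corresponding point, since otherwise
infinitely many invariant curves would pass through it. So we may assume that
$h$ is regular and vanishes there. Its homogeneous term of lowest degree is
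killed by the linear part of the vector field. This gives $i+j\lambda(s)=0$
for some integers $(i,j)\ne(0,0)$.

So $\lambda(s)\in\QQ$ for all $s\in S(k)$, and $\lambda$ is constant.
Therefore all zeros of every $\F_s$ are reduced, and its first integral is a
morphism $X_s\to\PP^1$. The Stein factorization is a tame fibration defining
$\F_s$. We conclude by Theorem~\ref{main} 2).
\end{proof}

Applied to the form $dy-R(x,y,s)\,dx$ on $\PP^2$, this answers question~1. The
kernel of a derivation commutes with algebraic extensions of the field of
scalars. So there is even a single first integral in $\bar\QQ(x,y,s)$, which
serves for all $s$ outside a hypersurface.

\begin{Corollary}\label{codim1}
Theorem~\ref{char0} holds for families of foliations of codimension one on
smooth projective varieties of any dimension $d\ge2$.
\end{Corollary}

\begin{proof}
Embed $X$ into a projective space over $S$. Let $S'$ be the variety of pairs
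$(s,\Lambda)$, where $\Lambda$ is a linear subspace of codimension $d-2$ which
cuts $X_s$ transversally in a surface on which $\omega_s$ does not vanish
identically. A first integral of $\F_s$ restricts to a first integral on this
surface. By Theorem~\ref{char0} over an open subset of $S'$, the generic
surface section of $X_\be$ has a first integral. Hence the general surface
sections of $X_\be$ have first integrals of bounded degree.

By the Lefschetz principle we may now work over $\CC$. Let $\mathcal L$ be the
local leaf through a general point $x$. For general $\Lambda\ni x$, the germ
$\mathcal L\cap\Lambda$ lies on an algebraic curve of bounded degree. These
curves form an irreducible algebraic family. A non-empty analytic open subset
of its total space maps into $\mathcal L$, and the image has non-empty
interior in $\mathcal L$. So the family sweeps out a hypersurface containing
$\mathcal L$. Thus the general leaf is algebraic, and a first integral exists
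by \cite{Jo}.
\end{proof}

\section{Tame reductions in mixed characteristic}

We use the following result of Bost \cite[Theorem~2.3]{Bo}. Let $G$ be an
algebraic group over a number field, and let $\mathfrak h\subset\Lie G$ be a
Lie subalgebra whose reduction at almost every finite place is closed under
$p$-th powers. Then $\mathfrak h$ is the Lie algebra of an algebraic subgroup.

\begin{Theorem}\label{mixed}
Let $S$ be an integral scheme, flat and of finite type over $\ZZ$, and let
$(X,\F)$ be a family of foliated surfaces over $S$. Assume that $\F_s$ is
$p$-closed for all closed points $s$ of a dense open subset, and that it is
defined by a tame fibration for a dense set of closed points. Then $\F_\be$
has a rational first integral.
\end{Theorem}

\begin{proof}
By Theorem~\ref{main} 1) we may assume that $\F_\be$ is Euclidean. We refine
$S$ so that the triple $(Y,E,\alpha)$ of Definition~\ref{def:euclid} spreads
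out. By Theorem~\ref{char0}, applied to a component of $S\otimes\bar\QQ$, it
suffices to treat the fibre over an arbitrary point of $S(\bar\QQ)$. So we may
assume that everything is defined over a number field, and that $\F$ is
$p$-closed at almost all places. Then so is the foliation defined by $\alpha$
on $Y$.

Suppose that $\F$ has no rational first integral. Then neither has this
foliation on $Y$. Let $a:Y\setminus E\to G$ be the quasi-Albanese map. Here
$G$ is a semi-abelian variety, and $a^*$ identifies $(\Lie G)^*$ with
$H^0(Y,\Omega^1_Y(\log E))$ (see \cite{Ii}). Write $\alpha=a^*\theta$ and
consider the linear map
\[
(\Lie G)^*\longrightarrow H^0(Y,\Omega^2_Y(\log E)),\qquad
\theta'\longmapsto a^*\theta'\wedge\alpha .
\]
If $\theta'$ lies in its kernel, then $a^*\theta'=h\alpha$ for a rational
function $h$. Both forms are closed, so $dh\wedge\alpha=0$ and $h$ is
constant. Thus the kernel is spanned by $\theta$. The same is then true after
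reduction at almost every place.

At such a place let $\mathcal C$ be the Cartier operator. For a closed form
$\beta$ and a vector field $D$ one has (see \cite[7.1.2]{Ka})
\[
(\mathcal C\beta)(D)^p=\beta(D^p)-D^{p-1}(\beta(D)).
\]
Take $\beta=\alpha$ and $D\ne0$ with $\alpha(D)=0$. By $p$-closedness we get
$\mathcal C\alpha\wedge\alpha=0$. Now $\mathcal C\theta$ is an invariant form
and $a^*\mathcal C\theta=\mathcal C\alpha$. Hence $\mathcal C\theta$ is a
scalar multiple of $\theta$. The same formula on $G$ shows that
$\ker\theta\subset\Lie G$ is closed under $p$-th powers.

By Bost's theorem, $\ker\theta=\Lie G'$ for an algebraic subgroup $G'$ of
codimension $1$. So $\alpha$ is the pull-back of a form on the curve $G/G'$.
This gives a first integral, a contradiction.
\end{proof}

\begin{Corollary}
A foliation on a smooth complex projective surface has algebraic leaves if and
only if, after finitely many blow-ups and spreading out, its reductions at all
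closed points of a dense open subset of the base are defined by tame
fibrations.
\end{Corollary}

\begin{proof}
A foliation defined by a fibration is $p$-closed, so the condition is
sufficient by Theorem~\ref{mixed}. Conversely, a first integral gives a
fibration after blowing up and taking the Stein factorization. We spread it
out together with the components of its singular fibres, and we invert their
multiplicities.
\end{proof}

\begin{Remark}\label{wild}
We do not know whether the word ``tame'' can be removed from
Theorem~\ref{mixed}. Let $V$ be a connection of rank $2$ with trivial
determinant on a projective curve, almost all of whose reductions underlie
stratified bundles. Over a finite field such a stratified bundle has a finite
monodromy group $\Pi$ (see \cite{EK}). So the horizontal foliation on $\PP(V)$
reduces to one defined by a fibration over $\PP^1/\Pi$, which may be wild if
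$p$ divides the order of $\Pi$. Theorem~\ref{mixed} for wild fibrations would
therefore show that $V$ has finite monodromy, which is the rank $2$ case of
the weak $p$-curvature conjecture of \cite{EK} for such connections.
\end{Remark}

\begin{thebibliography}{EST}

\bibitem[An]{An} Y. Andr\'e, Sur la conjecture des $p$-courbures de
Grothendieck--Katz et un probl\`eme de Dwork, in: \emph{Geometric aspects of
Dwork theory}, de Gruyter, 2004, 55--112.

\bibitem[Bo]{Bo} J.-B. Bost, Algebraic leaves of algebraic foliations over
number fields, \emph{Publ. Math. IH\'ES} 93 (2001), 161--221.

\bibitem[Br]{Br} M. Brunella, \emph{Birational geometry of foliations}, IMPA
Monographs 1, Springer, 2015.

\bibitem[CD]{CD} G. Casale, D. Davy, Sp\'ecialisation du groupo\"ide de Galois
d'un champ de vecteurs, \emph{Ann. Inst. Fourier} 72 (2022).

\bibitem[CC]{CC} D. V. Chudnovsky, G. V. Chudnovsky, Applications of Pad\'e
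approximations to the Grothendieck conjecture on linear differential
equations, Lecture Notes in Math. 1135, Springer, 1985, 52--100.

\bibitem[EST]{EST} T. Ekedahl, N. Shepherd-Barron, R. Taylor, A conjecture on
the existence of compact leaves of algebraic foliations, preprint, 1999.

\bibitem[EG]{EG} H. Esnault, M. Groechenig, The Grothendieck--Katz conjecture
for privileged local systems, arXiv:2606.16873.

\bibitem[EK]{EK} H. Esnault, M. Kisin, $D$-modules and finite monodromy,
\emph{Selecta Math.} 24 (2018), 145--155.

\bibitem[EL]{EL} H. Esnault, A. Langer, On a positive equicharacteristic
variant of the $p$-curvature conjecture, \emph{Doc. Math.} 18 (2013), 23--50;
arXiv:1108.0103.

\bibitem[Fa]{Fa} G. Faltings, Complements to Mordell, in: \emph{Rational
points}, Vieweg, 1984.

\bibitem[Gr]{Gr} P. Grabowski, On algebraic integrability of vector fields
with rational function coefficients that separate variables,
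arXiv:2609.00974.

\bibitem[Hr]{Hr} E. Hrushovski, Computing the Galois group of a linear
differential equation, \emph{Banach Center Publ.} 58 (2002), 97--138.

\bibitem[Ig]{Ig} J. Igusa, A fundamental inequality in the theory of Picard
varieties, \emph{Proc. Nat. Acad. Sci. USA} 41 (1955), 317--320.

\bibitem[Ii]{Ii} S. Iitaka, Logarithmic forms of algebraic varieties,
\emph{J. Fac. Sci. Univ. Tokyo} 23 (1976), 525--544.

\bibitem[Jo]{Jo} J.-P. Jouanolou, Hypersurfaces solutions d'une \'equation de
Pfaff analytique, \emph{Math. Ann.} 232 (1978), 239--245.

\bibitem[Ka]{Ka} N. Katz, Algebraic solutions of differential equations
($p$-curvature and the Hodge filtration), \emph{Invent. Math.} 18 (1972),
1--118.

\bibitem[LL]{LL} Y. H. J. Lam, D. Litt, $p$-curvature and non-abelian
cohomology, arXiv:2601.07933.

\bibitem[La]{La} S. Lang, \emph{Fundamentals of Diophantine geometry},
Springer, 1983.

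\bibitem[LN]{LN} A. Lins Neto, Some examples for the Poincar\'e and Painlev\'e
problems, \emph{Ann. Sci. \'Ecole Norm. Sup.} 35 (2002), 231--266.

\bibitem[Li1]{Li1} Y. Liu, Holonomy and integrability of $p$-closed
foliations, arXiv:2608.26813.

\bibitem[Li2]{Li2} Y. Liu, Algebraic integrability of $p$-closed corank one
foliations, arXiv:2611.39254.

\bibitem[Mu]{Mu} D. Mumford, A remark on Mordell's conjecture, \emph{Amer. J.
Math.} 87 (1965), 1007--1016.

\bibitem[No]{No} R. Noot, Abelian varieties---Galois representation and
properties of ordinary reduction, \emph{Compositio Math.} 97 (1995), 161--171.

\bibitem[PS]{PS} J. V. Pereira, R. Svaldi, Effective algebraic integration in
bounded genus, \emph{Algebr. Geom.} 6 (2019), 454--485.

\bibitem[PP]{PP} The Poincar\'e problem for rational first integrals,
preprint, arXiv:2612.32200.

\bibitem[Se]{Se} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem},
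Vieweg, 1989.

\bibitem[Za]{Za} Yu. G. Zarhin, Abelian varieties over fields of finite
characteristic, \emph{Cent. Eur. J. Math.} 12 (2014), 659--674.

\bibitem[Zh]{Zh} S. Zhang, Admissible pairing on a curve, \emph{Invent. Math.}
112 (1993), 171--193.

\end{thebibliography}

\end{document}
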